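\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\ep{\varepsilon}
\def\one{\mathbf{1}}

\begin{document}

\title{Logarithmic Growth in Fourier--Stieltjes Algebras:\\ Kahane's Conjecture, the Spine and Homomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}{\small
For a connected locally compact group $H$ and a unimodular function $u$ in the Fourier--Stieltjes algebra $B(H)$, we show that $\|u^n\|=o(\log n)$ forces $u$ to be a constant multiple of a character. When $H$ is the circle, this is the strengthening of the Beurling--Helson theorem that Kahane conjectured in 1962. We then find every $u$ for which $\|u^n\|=O(\log n)$. On the circle these are exactly the piecewise linear maps. In general each of them is a character times a piecewise linear function of a single homomorphism into $\T$ or $\R$, and lies in the spine of $B(H)$. It is enough that the Ces\`aro means of the norms obey these bounds along a subsequence. We apply the results to homomorphisms of Beurling algebras into $B(H)$, and give examples showing that both thresholds are exact and that connectedness is needed.
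}\end{abstract}

\section{Introduction}

\subsection{Background and plan}

For locally compact groups $G$ and $H$, one expects a homomorphism from the Fourier algebra $A(G)$ into the Fourier--Stieltjes algebra $B(H)$ to come from the group structure. When the groups are abelian, P.J. Cohen showed that it is composition with a continuous piecewise affine map \cite{Coh}. M. Ilie and N. Spronk obtained the same description for completely bounded homomorphisms when $G$ is amenable (\cite{Il-Sp}, see also \cite{Daws}), and showed that the range then lies in the spine $A^*(H)$ \cite{Il-Spr1}. Contractive homomorphisms were described by H.L. Pham \cite{Pham}, and larger domains were taken up by R. Stokke \cite{Sto21}. Recently Spronk, Stokke and A. Thamizhazhagan classified the completely positive, the completely contractive and, for amenable $G$, the completely bounded homomorphisms on every generalized spine algebra \cite{SST}.

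All of these theorems start from a uniform bound. We ask how far that bound can be relaxed before the affine structure is lost, and what replaces it at that point. The question is an old one, even for $G=H=\T$. There the classification is the theorem of A. Beurling and H. Helson \cite{BH}: a continuous map $u:\T\to\T$ with $\sup_n\|u^n\|_{A(\T)}<\infty$ is affine. J.-P. Kahane showed that $\|u^n\|_{A(\T)}$ has order $\log n$ when $u$ is piecewise linear and not affine \cite{Kah56}. In his 1962 congress address he conjectured that
\[
\|u^n\|_{A(\T)}=o(\log n)\quad\text{implies that $u$ is affine}
\]
\cite{Kah62}; see also \cite[Chapter VI]{Kah70}. The first result allowing unbounded norms is due to V.V. Lebedev \cite{Leb12}, who reached $o\big((\log\log n/\log\log\log n)^{1/12}\big)$. The best result known to us is that of S.V. Konyagin and I.D. Shkredov \cite{KS}, who reached $o\big((\log n)^{1/22}(\log\log n)^{-3/11}\big)$. In the other direction, Lebedev constructed nowhere linear $C^1$ maps whose growth exceeds $\log n$ by an arbitrarily slow factor \cite{Leb10}. This left open which maps have exactly logarithmic growth.

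We settle both questions, and do so on every connected group. For unimodular $u$ in $B(H)$, put
\[
\Lambda(u)=\liminf_{N\to\infty}\frac{1}{N\log N}\sum_{n=1}^N\|u^n\|_{B(H)} .
\]
On the circle we obtain the following trichotomy (Corollary \ref{circle}):
\[
\begin{array}{ll}
\Lambda(u)=0 & \text{if $u$ is affine,}\\
10^{-7}\le\Lambda(u)<\infty & \text{if $u$ is piecewise linear and not affine,}\\
\Lambda(u)=\infty & \text{in all other cases.}
\end{array}
\]
For any connected $H$, Theorem \ref{main} shows that $\Lambda(u)<10^{-7}$ forces $u$ to be affine. It also shows that $\Lambda(u)<\infty$ exactly when $u=\chi\cdot(w\circ\theta)$, where $\chi$ is a character, $\theta$ is a homomorphism into $\T$ or $\R$, and $w$ is piecewise linear and, on $\R$, periodic outside a compact set. Such a function lies in a generalized spine algebra built from two topologies.

Section 2 collects five lemmas. In Section 3 we prove Kahane's conjecture. Following Cohen, we pass from $u$ to its graph, which we thicken to width $1/N$. Near a point where the graph lies on one side of a line, we apply the test function that O.C. McGehee, L. Pigno and B. Smith \cite{MPS} devised for Littlewood's conjecture (proved independently by Konyagin \cite{Kon}). The slope of the line is chosen by R. Kaufman's averaging argument for projections \cite{Kau}. The resulting bound is local and has an absolute constant. In Section 4 we use this to show that, under logarithmic growth, the non-linear part of the graph is the support of a Fourier--Stieltjes transform on the discrete plane that is bounded away from zero there. This forces that part of the graph to be discrete. Section 5 treats connected groups, with the help of B. Host's idempotent theorem \cite{Host}. Section 6 contains the consequences for homomorphisms, and the examples.

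\subsection{Basic definitions}

Throughout, $H$ is a locally compact group and $H_d$ is the same group with the discrete topology. Characters and one-parameter subgroups are continuous. A norm without a subscript is that of a Fourier--Stieltjes algebra.

We use the following facts from \cite{Eym}. Each $u$ in $B(H)$ can be written as $\langle\pi(\cdot)\xi|\eta\rangle$, with $\pi$ a continuous unitary representation and $\|\xi\|\|\eta\|=\|u\|$. In particular, $u$ is uniformly continuous on both sides. Translations and complex conjugation are isometries of $B(H)$, and composition with a continuous homomorphism is contractive. For a closed normal subgroup $N$, the elements of $B(H)$ that are constant on cosets of $N$ form an isometric copy of $B(H/N)$. The inclusion $B(H)\subseteq B(H_d)$ is isometric, and the unit ball of $B(H_d)$ is compact for pointwise convergence. Elements of $B(H)$ with compact support belong to $A(H)$.

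The elements of $B(\R^m)$ are the transforms $\widehat\nu(z)=\int e^{iz\cdot\xi}\,d\nu(\xi)$ of finite measures, and $\|\widehat\nu\|=\|\nu\|$. A function $f$ has norm at most $M$ in $B((\R^m)_d)$ if and only if
\begin{equation}\label{BE}
\Big|\sum_j c_jf(z_j)\Big|\le M\sup_{\xi\in\R^m}\Big|\sum_j c_je^{iz_j\cdot\xi}\Big|
\end{equation}
for all finite sums. We identify $A(\T)$ with the $2\pi$-periodic elements of $B(\R)$.

A function $u:H\to\T$ is \emph{affine} if it is a constant multiple of a character. The quantity $\Lambda(u)$ lies between the lower and upper limits of $\|u^n\|/\log n$. It does not increase when $u$ is translated or composed with a continuous homomorphism.

Let $w=e^{i\phi}$, with $\phi:\R\to\R$ continuous. A \emph{break point} of $w$ is a point having no neighbourhood on which $\phi$ is affine. The closed set of break points is denoted by $Z(w)$. We call $w$ \emph{polygonal} if every bounded interval contains only finitely many break points. On $\T$, the polygonal functions are the piecewise linear maps mentioned above. A polygonal function on $\R$ is \emph{periodic at infinity} if it agrees outside a compact set with one periodic polygonal function.

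Our notation for spines follows \cite{Il-Spr1,SST}. A continuous dense-range homomorphism $\eta_\tau$ of $H$ into a locally compact group $H_\tau$ induces a topology $\tau$ on $H$, and $A_\tau(H)=A(H_\tau)\circ\eta_\tau$. One has $A_\sigma(H)A_\tau(H)\subseteq A_{\sigma\vee\tau}(H)$. The almost periodic compactification gives the topology $\tau_{ap}$. The \emph{spine} $A^*(H)$ is the closed span of all the $A_\tau(H)$. Restricting $\tau$ to a join semilattice $\mathcal D$ gives the \emph{generalized spine algebra} $A^*_{\mathcal D}(H)$.

\section{Preliminary results}

The first lemma is the easy half of our classification. On the circle it is Kahane's upper bound.

\begin{lem}\label{upper}
Let $w$ be polygonal, and suppose that it agrees outside a compact set with the periodic polygonal function $w_0$. Then $w_0\in B(\R)$, $w-w_0\in A(\R)$, and $\|w^n\|=O(\log n)$.
\end{lem}

\begin{proof}
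Let $g_n$ be either $w_0^n$, viewed on a circle, or $w^n-w_0^n$. It is continuous and is supported on a fixed finite number of bounded intervals. On each of these it is a sum of at most two unimodular multiples of exponentials $e^{inst}$, with $s$ in a fixed finite set $S$. Its Fourier transform is therefore bounded by $C\sum_{s\in S}(1+|\xi-ns|)^{-1}$, so the frequencies $|\xi|\le n^2$ contribute $O(\log n)$ to the norm. Since $\|g_n'\|_2=O(n)$, the other frequencies contribute $O(1)$ by the Cauchy--Schwarz inequality.
\end{proof}

\begin{lem}\label{nojump}
If $f\in B(\R_d)$ equals $a$ on $(-r,0)$ and $b$ on $(0,r)$, then $a=b$.
\end{lem}

\begin{proof}
For $m\in\N$ and $0<\delta<r/m$, (\ref{BE}) gives
\[
|b-a|\sum_{k=1}^m\frac1k=\Big|\sum_{k=1}^m\frac{f(k\delta)-f(-k\delta)}{k}\Big|\le2\|f\|\sup_t\Big|\sum_{k=1}^m\frac{\sin kt}{k}\Big|.
\]
The right side is bounded in $m$.
\end{proof}

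The next argument is of a kind familiar from the theory of generalized characters \cite{HMP}. Its limits are taken along a fixed free ultrafilter on $\N$.

\begin{lem}\label{iterated}
Let $\Gamma$ be a discrete abelian group, let $q\in B(\Gamma)$, and let $(z_k)$ be a sequence with $\inf_k|q(z_k)|>0$. There is $r\ge1$ such that
\[
\lim_{k_0}\lim_{k_1}\cdots\lim_{k_{2r}}q(\ep_0z_{k_0}+\ep_1z_{k_1}+\dots+\ep_{2r}z_{k_{2r}})\ne0
\]
for every choice of signs $\ep_j=\pm1$ with $\sum_j\ep_j=1$.
\end{lem}

\begin{proof}
Write $q=\widehat\nu$, where $\nu$ is a measure on the dual group. Let $\chi$ be the weak$^*$ limit of the characters $z_k$ in $L^\infty(|\nu|)$. The iterated limit equals $\int\chi|\chi|^{2r}d\nu$, whatever the order of the signs. If this vanished for all $r\ge1$, then $\int\chi\,d\nu=\int\chi(1-|\chi|^2)^md\nu$ for all $m$. The right side tends to $0$ by dominated convergence, whereas $\int\chi\,d\nu=\lim_kq(z_k)\ne0$.
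\end{proof}

\begin{lem}\label{cosets}
Let $\Gamma$ be a discrete group and suppose that $\one_E\in B(\Gamma)$. Then $E$ is a finite union of sets $C\setminus(C_1\cup\dots\cup C_k)$, where $C$ is a coset, $k\ge0$, and the $C_j$ are subcosets of infinite index. Each such $C$ is covered by finitely many left translates of $E$.
\end{lem}

\begin{proof}
By Host's theorem \cite{Host}, $E$ belongs to the ring of sets generated by the cosets of $\Gamma$. So $E$ is a finite union of sets $C\setminus\bigcup_j C_j$ with subcosets $C_j$ of $C$. Splitting $C$ into cosets of a subgroup of finite index removes those $C_j$ that have finite index.

Let $L$ and $L_j$ be the stabilizers of $C$ and $C_j$ under left translation. Each $L_j$ has infinite index in $L$. A group is not a finite union of cosets of infinite index \cite{Neu}, so we can choose $g_0,\dots,g_k$ in $L$ successively with $g_i^{-1}g_{i'}\notin L_j$ for all $j$ and all $i\ne i'$. For each $j$, a point of $C$ lies in at most one of the sets $g_iC_j$. Hence it lies in $g_i(C\setminus\bigcup_jC_j)$ for some $i$.
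\end{proof}

\begin{lem}\label{lie}
If $H$ is connected, there is a directed system of simply connected Lie groups $L_j$, with compatible continuous homomorphisms $\iota_j:L_j\to H$, such that $\bigcup_j\iota_j(L_j)$ is dense in $H$.
\end{lem}

\begin{proof}
By Iwasawa's splitting theorem \cite{Iwa,MZ}, $H=K\iota(L)$. Here $K$ is a compact normal subgroup, $L$ is a simply connected Lie group, and $\iota$ is a continuous homomorphism whose image commutes with $K$. Let $K_0$ be the identity component of $K$. The quotient of $H$ by the closure of $K_0\iota(L)$ is connected and is also a quotient of $K/K_0$, so it is trivial.

The group $K_0$ is a quotient of $Y\times\prod_iS_i$, where $Y$ is compact, connected and abelian and the $S_i$ are simply connected compact Lie groups \cite[Theorem 9.24]{HM}. The one-parameter subgroups of $Y$ generate a dense subgroup of $Y$. So we may take the groups $L\times\R^F\times\prod_{i\in F'}S_i$, where $F$ is a finite set of one-parameter subgroups of $Y$ and $F'$ is a finite set of indices.
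\end{proof}

\section{A logarithmic lower bound}

We begin with a form of the McGehee--Pigno--Smith inequality for the plane. The construction in the proof is theirs \cite{MPS}. Points of $\R^2$ are written $z=(x,y)$.

\begin{lem}\label{mps}
Let $F\in A(\R^2)$ have compact support, and put $M_j(t)=\iint_{y\le t}|F|^j\,dx\,dy$ for $j=1,2$. Suppose that $t_1<\dots<t_p$ and $L>0$ satisfy
\[
0<M_1(t_k)\le L\,M_2(t_k)\quad(k\le p),\qquad M_2(t_{k+1})\ge4M_2(t_k)\quad(k<p).
\]
Then $\|F\|\ge p/(9L)$.
\end{lem}

\begin{proof}
Write $F=\widehat f$, with $f\in L^1\cap L^2$. For $G\in L^2(\R^2)$ we have $\int f\widehat G=\int FG$ and $\|\widehat G\|_2=2\pi\|G\|_2$. Put
\[
G_k=\overline F\,\one_{\{y\le t_k\}}/M_2(t_k),\qquad g_k=\widehat{G_k}.
\]
Then $|g_k|\le L$, $\int fg_k=1$ and $\|G_k\|_2=M_2(t_k)^{-1/2}$. Write $|g_k|=\widehat{V_k}$, and let $h_k$ be the transform of $2V_k\one_{\{y<0\}}$. Then $\operatorname{Re}h_k=|g_k|$ and $\|h_k\|_2=\sqrt2\|g_k\|_2$. With $\ep=1/(3L)$, define
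\[
E_k=\exp\Big(-\ep\sum_{j>k}h_j\Big),\qquad\Psi=\sum_{k=1}^pg_kE_k .
\]
Comparison with an integral gives
\[
|\Psi|\le\sum_k|g_k|\exp\Big(-\ep\sum_{j>k}|g_j|\Big)\le e^{\ep L}\int_0^\infty e^{-\ep s}\,ds<4.5\,L .
\]

For almost every value of its first variable, $h_j$ is, in its second variable, an $H^2$ function of the lower half-plane with non-negative real part. Since $|e^{-\zeta}-1|\le|\zeta|$ when $\operatorname{Re}\zeta\ge0$, the function $E_k-1$ is also of class $H^2$ in that variable, and is bounded by $\ep\sum_{j>k}|h_j|$. So $E_k-1$ is the transform of an $L^2$ function supported in $\{y\le0\}$. It follows that $g_k(E_k-1)=\widehat{R_k}$, where $R_k$ is supported in $\{y\le t_k\}$ and
\[
\|R_k\|_2\le\sqrt2\,L\ep\sum_{j>k}M_2(t_j)^{-1/2}\le\tfrac{\sqrt2}{3}M_2(t_k)^{-1/2}.
\]
Hence $|\int fg_k(E_k-1)|=|\int FR_k|\le\sqrt2/3<1/2$. Thus $p/2\le|\int f\Psi|\le4.5\,L\|f\|_1$.
\end{proof}

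\begin{lem}\label{slope}
Let $\phi$ be a continuous real function on a compact interval $I$, and suppose that $\phi$ is not affine. There are $s\in\R$ and a sign such that $g(x)=\pm(\phi(x)-sx)$ has the following properties.
\begin{itemize}
\item[(a)] The minimum of $g$ on $I$ is attained at exactly one point, which is interior to $I$.
\item[(b)] For some $C$, we have $|\{x\in I:t\le g(x)\le t+\ep\}|\le C\ep^{1/3}$ for all $t\in\R$ and $\ep>0$.
\end{itemize}
\end{lem}

\begin{proof}
Changing the sign of $\phi$ if necessary, we may suppose that some point of its graph lies strictly below the chord. Put $g_s(x)=\phi(x)-sx$. For $s$ in a bounded interval $S$ about the slope of the chord, $g_s$ attains its minimum only at interior points. The function $s\mapsto\min g_s$ is concave, and $-x$ is a supergradient of it whenever $x$ minimizes $g_s$. So the minimizer is unique for all but countably many $s$.

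Let $e_s(\ep)$ be the area of $\{(x,x')\in I^2:|g_s(x)-g_s(x')|\le\ep\}$. Then
\[
\int_Se_s(\ep)\,ds\le\iint_{I^2}\min\Big(|S|,\frac{2\ep}{|x-x'|}\Big)dx\,dx'\le C\ep^{3/4}.
\]
Hence $\sum_{j\ge0}2^{2j/3}e_s(2^{-j})<\infty$ for almost every $s$ in $S$. The square of the measure in (b) is at most $e_s(\ep)$, so (b) holds for these $s$.
\end{proof}

Let $u=e^{i\phi}$ be a unimodular element of $B(\R)$. We thicken its graph with the normalized Fej\'er kernel
\[
K_N(t)=\frac{1-\cos Nt}{N^2(1-\cos t)}=\sum_{|n|<N}\frac{N-|n|}{N^2}e^{int}.
\]
This kernel is even, $0\le K_N\le1$, and $\int_{-\pi}^\pi K_N=2\pi/N$. Also $K_N(t)\ge1/2$ for $|t|\le1/N$, and $K_N(t)\le\pi^2/(Nt)^2$ for $|t|\le\pi$. The function
\[
F_N(x,y)=K_N(\phi(x)-y)
\]
belongs to $B(\R^2)$, and
\begin{equation}\label{FN}
\|F_N\|\le\frac1N+\frac2N\sum_{n=1}^N\|u^n\| .
\end{equation}

\begin{prop}\label{local}
Let $x_0\in Z(u)$, and let $b\in B(\R^2)$ satisfy $b(x_0,\phi(x_0))=1$. Then
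\[
\liminf_{N\to\infty}\frac{\|bF_N\|}{\log N}\ge c_1:=2\cdot10^{-7}.
\]
\end{prop}

\begin{proof}
Choose a compact interval $I$ centred at $x_0$ on which $\frac12<|b(x,\phi(x))|<2$. Apply Lemma \ref{slope}, and let $x_1$ be the minimizer. The affine substitution
\[
(x,y)\mapsto(x_1+x,\ \phi(x_1)+sx\pm y)
\]
preserves norms. After making it, we have $F_N(x,y)=K_N(g(x)-y)$, where $g(0)=0$. There are $r,\rho\in(0,1]$ such that $0<g(x)\le1$ for $0<|x|\le r$, such that $g$ satisfies Lemma \ref{slope}(b) on $[-r,r]$, and such that $\frac12\le|b|\le2$ on $[-r,r]\times[-\rho,\rho]$.

The function $v(x,y)=(1-|x|/r)_+(1-|y|/\rho)_+$ has norm one. We apply Lemma \ref{mps} to $F=vbF_N$, whose norm is at most $\|bF_N\|$. Put
\[
\mu(t)=|\{x\in[-r,r]:g(x)\le t\}|.
\]
Then $\mu$ is continuous, $\mu(0)=0$, and $\mu(t)>0$ for $t>0$. Choose $t_*\in(0,\rho/2]$ so small that $g(x)>t_*$ whenever $r/2\le|x|\le r$. Let $0<t\le t_*$ and $N\ge2/\rho$.

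On the set where $|x|\le r$, $g(x)\le t$ and $g(x)-1/N\le y\le g(x)$, we have $y\le t$, $v\ge1/4$ and $|F|\ge1/16$. Therefore
\[
M_2(t)\ge\frac{\mu(t)}{256N}.
\]
For an upper bound, use $|F|\le2K_N(g(x)-y)$, and treat separately the points $x$ with $g(x)\le t+N^{-1/2}$ and those with $g(x)>t+N^{-1/2}$. This gives
\[
M_1(t)\le\frac{4\pi}{N}\mu(t+N^{-1/2})+4\pi^2N^{-3/2}\le\frac{4\pi}{N}\big(\mu(t)+\delta_N\big),\qquad\delta_N=C'N^{-1/6},
\]
where $C'$ does not depend on $t$ or $N$. Thus, whenever $\mu(t)\ge\delta_N$,
\[
\frac{\mu(t)}{256N}\le M_2(t)\le2M_1(t)\le\frac{16\pi\mu(t)}{N},\qquad\text{and so}\qquad M_1(t)\le2^{13}M_2(t).
\]

Choose $t_1<\dots<t_p\le t_*$ with $\mu(t_k)=2^{16(k-1)}\delta_N$, and with $p$ as large as possible. Then $p=\log N/(96\log2)+O(1)$. Since $2^{16}>4\cdot256\cdot16\pi$, we have $M_2(t_{k+1})\ge4M_2(t_k)$. Lemma \ref{mps} gives $\|F\|\ge p/(9\cdot2^{13})$, and $9\cdot2^{13}\cdot96\log2<5\cdot10^6$.
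\end{proof}

Taking $b=1$ and using (\ref{FN}), we obtain a statement that contains Kahane's conjecture. We have made no attempt to optimize the constant.

\begin{thm}\label{kahane}
If $u\in B(\R)$ is unimodular and not affine, then $\Lambda(u)\ge10^{-7}$.
\end{thm}

\section{Logarithmic growth on the line}

\subsection{Break points are isolated}

Let $u=e^{i\phi}\in B(\R)$ satisfy $\Lambda(u)<\infty$. Put $Z=Z(u)$ and
\[
Z^\sharp=\{(x,y):x\in Z,\ y\in\phi(x)+2\pi\Z\}.
\]
Proposition \ref{local} says that each point of $Z^\sharp$ carries a fixed share of the norm of $F_N$. We record these shares in a single function.

\begin{prop}\label{gap}
There are $q\in B((\R^2)_d)$ and $\delta>0$ such that $q\ge\delta$ on $Z^\sharp$ and $q=0$ elsewhere.
\end{prop}

\begin{proof}
Choose $\ell<\infty$ and an infinite set $\mathcal N$ of integers such that $\sum_{n\le N}\|u^n\|\le\ell N\log N$ and $\|F_N\|\le3\ell\log N$ for $N\in\mathcal N$. For $r>0$, the function $b_r(x,y)=(1-|x|/r)_+(1-|y|/r)_+$ is the transform of a continuous probability density $\beta_r$. Put
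\[
a_{N,r}(z)=\|b_r(\cdot-z)F_N\| .
\]
If $z\in Z^\sharp$, then $\liminf_Na_{N,r}(z)/\log N\ge c_1$ for every $r$. This follows from Proposition \ref{local} and the periodicity of $F_N$ in $y$.

We claim that if $z=(x_0,y_0)\notin Z^\sharp$ and $r$ is small, then $a_{N,r}(z)$ is bounded for $N\in\mathcal N$. If $x_0\notin Z$, then near $z$ the function $F_N$ agrees with some $K_N(sx+c-y)$, which has norm one. If $x_0\in Z$, then $1-\cos(\phi(x)-y)$ has no zero near $z$. By Wiener's lemma, the quotient $b'$ of $b_r(\cdot-z)$ by this function belongs to $A(\R^2)$. Hence
\[
a_{N,r}(z)\le N^{-2}\|b'\|(1+\|u^N\|)\le N^{-2}\|b'\|(1+\ell N\log N),
\]
which proves the claim.

Now fix $N$ and $r$, and write $F_N=\widehat\nu$. For $\eta\in\R^2$, define a measure $\nu_\eta$ by $d\nu_\eta(\xi)=\beta_r(\eta-\xi)\,d\nu(\xi)$. The function $b_r(\cdot)F_N(z+\cdot)$ is the transform of $\eta\mapsto\widehat{\nu_\eta}(z)$. Therefore
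\[
a_{N,r}(z)=\int|\widehat{\nu_\eta}(z)|\,d\eta,\qquad\text{while}\qquad\int\|\nu_\eta\|\,d\eta=\|F_N\| .
\]
With the convention $0/0=0$, put
\[
q_{N,r}(z)=\int\frac{|\widehat{\nu_\eta}(z)|^2}{\|\nu_\eta\|}\,d\eta .
\]
As a function of $z$, the integrand has norm at most $\|\nu_\eta\|$ in $B(\R^2)$. So, by (\ref{BE}), $q_{N,r}$ has norm at most $\|F_N\|$ in $B((\R^2)_d)$. The Cauchy--Schwarz inequality and the bound $|\widehat{\nu_\eta}|\le\|\nu_\eta\|$ give
\[
a_{N,r}^2/\|F_N\|\le q_{N,r}\le a_{N,r}.
\]
Let $q_r$ be a pointwise cluster point of $q_{N,r}/\log N$ as $N\to\infty$ in $\mathcal N$, and let $q$ be a pointwise cluster point of $q_r$ as $r\to0$. Then $\|q\|\le3\ell$, $q\ge c_1^2/(3\ell)$ on $Z^\sharp$, and $q=0$ elsewhere.
\end{proof}

\begin{thm}\label{polygonal}
If $u\in B(\R)$ is unimodular and $\Lambda(u)<\infty$, then $u$ is polygonal.
\end{thm}

\begin{proof}
Suppose that points $x_k\in Z\setminus\{x\}$ converge to $x$. Put $z=(x,\phi(x))$, $z_k=(x_k,\phi(x_k))$ and $d_k=z_k-z$. Lemma \ref{iterated} applies to $(z_k)$ and the function $q$ of Proposition \ref{gap}. The points at which it evaluates $q$ are $z+\sum_j\ep_jd_{k_j}$. We use it to exclude two configurations.

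(i) \emph{Every $x_k$ is isolated in $Z$.} Take $\ep_0=1$ and fix $k_0$. If $k_1$ is large, and the later indices are large in terms of $k_1$, then $\sum_{j\ge1}\ep_jd_{k_j}$ is small and non-zero. Since $z_{k_0}$ is isolated in $Z^\sharp$, the point $z+\sum_j\ep_jd_{k_j}$ is outside $Z^\sharp$. So the iterated limit is $0$, which is impossible.

(ii) \emph{There is a linear functional $\lambda$ with $\lambda(z'-z)\ge0$ for all $z'\in Z^\sharp$ near $z$, and with $\lambda(d_k)>0$ for all $k$.} Take $\ep_0=-1$. If $k_0$ is large, and the later indices are large in terms of $k_0$, then $\sum_j\ep_jd_{k_j}$ is small and $\lambda$ is negative on it. Again the iterated limit is $0$, which is impossible.

Now suppose that $Z$ has an accumulation point. By (i), it lies in an open interval $I$ that contains no isolated point of $Z$. If $I\not\subseteq Z$, some component of $I\setminus Z$ has an endpoint $x$ in $I\cap Z$. This point is a limit of points of $Z$ from the other side, so (ii) occurs with $\lambda$ equal to plus or minus the first coordinate. If $I\subseteq Z$, Lemma \ref{slope}(a) provides a strict local minimum of $\pm(\phi(x)-sx)$ in $I$, so (ii) occurs with $\lambda(x,y)=\pm(y-sx)$. Hence $Z$ has no accumulation point.
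\end{proof}

\begin{cor}\label{circle}
Let $u:\T\to\T$ be continuous, and put $\Lambda(u)=\infty$ if $u\notin A(\T)$. Exactly one of the following holds:
\begin{itemize}
\item[(a)] $u$ is affine, and $\|u^n\|=1$ for all $n$;
\item[(b)] $u$ is polygonal and not affine, $\|u^n\|=O(\log n)$, and $\Lambda(u)\ge10^{-7}$;
\item[(c)] $u$ is not polygonal, and $\Lambda(u)=\infty$.
\end{itemize}
In particular, $\|u^n\|_{A(\T)}=o(\log n)$ if and only if $u$ is affine, and $\|u^n\|_{A(\T)}=O(\log n)$ if and only if $u$ is piecewise linear.
\end{cor}

\begin{proof}
Combine Lemma \ref{upper} with Theorems \ref{kahane} and \ref{polygonal}. For the last sentence, note that $u=u^{n+1}\overline{u^n}$ belongs to $A(\T)$ as soon as two consecutive powers do.
\end{proof}

\subsection{Jumps of the slope}

In this subsection $H$ is any locally compact group, $u\in B(H)$ is unimodular with $\Lambda(u)<\infty$, and $\gamma:\R\to H$ is a one-parameter subgroup. For each $h$, the function $t\mapsto u(h\gamma(t))$ is polygonal by Theorem \ref{polygonal}. Let $D^-_\gamma u(h)$ and $D^+_\gamma u(h)$ be the left and right derivatives of its phase at $t=0$. For $s\ne s'$, put
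\[
E_\gamma(s,s')=\{(h,u(h)):D^-_\gamma u(h)=s,\ D^+_\gamma u(h)=s'\}\subseteq H\times\T .
\]

\begin{prop}\label{jumps}
The following statements hold.
\begin{enumerate}
\item The functions $D^\pm_\gamma u$ take only finitely many values.
\item The indicator function of each $E_\gamma(s,s')$ belong to $B((H\times\T)_d)$.
\item The set $Z_\gamma=\{h:D^-_\gamma u(h)\ne D^+_\gamma u(h)\}$ is contained in a finite union of closed nowhere dense cosets.
\end{enumerate}
\end{prop}

\begin{proof}
Let $k_n(t)=1/t$ for $n^{-1/2}\le|t|\le1$, and $k_n(t)=0$ otherwise. There is an absolute constant $C_0$ such that $|\widehat{k_n}(\tau)|\le C_0\min(1,\sqrt n/|\tau|)$. Write $u^n=\langle\pi_n(\cdot)\xi_n|\eta_n\rangle$ with $\|\xi_n\|\|\eta_n\|=\|u^n\|$, and write $\pi_n(\gamma(t))=e^{itA_n}$ with $A_n$ self-adjoint. For $s\in\R$, define
\[
T_{n,s}(h)=\int u(h\gamma(t))^ne^{-inst}k_n(t)\,dt=\big\langle\pi_n(h)\,\widehat{k_n}(A_n-ns)\xi_n\,\big|\,\eta_n\big\rangle .
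\]
Then $\|T_{n,s}\|\le C_0\|u^n\|$. Put $j_s(h)=\one_{\{s\}}(D^+_\gamma u(h))-\one_{\{s\}}(D^-_\gamma u(h))$. The phase is linear on each side of $t=0$, near $0$. A side on which the slope is $s$ contributes $\pm\frac12u(h)^n\log n+O(1)$ to the integral. Any other side contributes $O(1)$, as integration by parts shows. So, for fixed $h$ and $s$,
\begin{equation}\label{asym}
T_{n,s}(h)=\tfrac12\,j_s(h)\,u(h)^n\log n+O(1).
\end{equation}

1. Let $S$ be a finite set of numbers $s$ for which $j_s\not\equiv0$. The points $ns$, $s\in S$, are separated by a constant multiple of $n$, so $\sup_\tau\sum_{s\in S}|\widehat{k_n}(\tau-ns)|^2\le C_0^2+o(1)$. By (\ref{asym}) and the spectral theorem,
\[
\big(\tfrac14|S|-o(1)\big)\log^2n\le\sum_{s\in S}\|T_{n,s}\|^2\le(C_0^2+o(1))\|u^n\|^2 .
\]
Hence $|S|\le4C_0^2\Lambda(u)^2$.

Suppose next that $j_s\equiv0$ and that $s$ is a value of $D^+_\gamma u$ or $D^-_\gamma u$ at $h$. A maximal interval on which the phase has slope $s$ can have no endpoint, so $u(h\gamma(t))=u(h)e^{ist}$ for all $t$. Let $P_s$ be the spectral projection of $A_1$ at the point $s$. Taking the mean in $t$ gives $\langle\pi_1(h)P_s\xi_1|\eta_1\rangle=u(h)$, and so $\|P_s\xi_1\|\ge1/\|\eta_1\|$. The projections $P_s$ are mutually orthogonal, so there are at most $\|u\|^2$ such values $s$.

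2. Let $J_s(h,y)=j_s(h)$ if $y=u(h)$, and $J_s(h,y)=0$ otherwise. By (\ref{asym}),
\[
J_s(h,y)=\lim_{N\to\infty}\frac{2}{N\log N}\sum_{n=1}^N\overline y^{\,n}\,T_{n,s}(h)
\]
at every point of $H\times\T$. The norms of the functions on the right are bounded along a subsequence, so $J_s\in B((H\times\T)_d)$. The indicator function of $E_\gamma(s,s')$ is $\frac14(J_s^2-J_s)(J_{s'}^2+J_{s'})$.

3. For $k\in\N$ and each value $s$ of $D^+_\gamma u$, consider the closed set of all $h$ such that $u(h\gamma(t))=u(h)e^{ist}$ for $0\le t\le1/k$. These countably many sets cover $H$, and their interiors miss $Z_\gamma$. By Baire's theorem, $Z_\gamma$ is nowhere dense. Now apply Lemma \ref{cosets} to each of the finitely many non-empty sets $E_\gamma(s,s')$. The projections to $H$ of the resulting cosets $C$ are cosets, and together they cover $Z_\gamma$. Each of them is covered by finitely many translates of $Z_\gamma$, so its closure is nowhere dense.
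\end{proof}

\subsection{Behaviour at infinity}

\begin{thm}\label{line}
Let $u\in B(\R)$ be unimodular with $\Lambda(u)<\infty$. Then $u$ is the product of a character and a polygonal function that is periodic at infinity.
\end{thm}

\begin{proof}
Take $\gamma(t)=t$ in Proposition \ref{jumps}, and apply Lemma \ref{cosets} to the sets $E_\gamma(s,s')$. These sets meet each compact subset of $\R\times\T$ in a finite set, and hence so do the cosets $C$. A discrete subgroup of $\R\times\T$ is either finite or has an infinite cyclic subgroup of finite index, and its subgroups of infinite index are finite. So there are finitely many progressions $A_i=a_i+p_i\Z$, with $p_i>0$, such that outside a compact interval
\begin{itemize}
\item $Z(u)$ is the union of the $A_i$;
\item the left and right slopes at the points of $A_i$ are constants $s_i^-\ne s_i^+$;
\item $u(a_i+kp_i)=c_i\zeta_i^k$ for some $c_i,\zeta_i\in\T$.
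\end{itemize}
We subdivide the progressions, delete repetitions and enlarge the interval, so that commensurable periods are equal and the $A_i$ are disjoint outside the interval.

We claim that all the periods are equal. Suppose that $p_2/p_1$ is irrational. Choose $x_m\in A_1$ with $x_m\to+\infty$ and $\operatorname{dist}(x_m,A_2)\to0$, and such that $x_m$ converges modulo each $p_i$. Let $I$ be the non-empty set of indices $i\ne1$ for which $\operatorname{dist}(x_m,A_i)\to0$. For $i\in I$, let $x_m+v_{m,i}$ be the point of $A_i$ nearest to $x_m$. For large $m$, the numbers $v_{m,i}$ $(i\in I)$ are distinct and non-zero.

For $l>m$, consider the reflected point $x'=2x_l-x_m$ of $A_1$. Modulo each $p_i$ it is close to the same limit as $x_m$. So there is $\rho>0$ such that, for large $m$ and much larger $l$, the break points within $\rho$ of $x_m$ are $x_m$ and the points $x_m+v_{m,i}$, while those within $\rho$ of $x'$ are $x'$ and the points $x'+2v_{l,i}-v_{m,i}$ $(i\in I)$.

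Fix a large $m$, choose $j\in I$ minimizing $|v_{m,j}|$, and put $v=v_{m,j}$ and $v'=2v_{l,j}-v$. Assume that $v>0$, the other case being symmetric. There is no break point strictly between $x_m$ and $x_m+v$. As $l\to\infty$ we have $2v_{l,i}-v_{m,i}\to-v_{m,i}$, so for large $l$ we have $v'<0$, and there is no break point strictly between $x'+v'$ and $x'$. Hence
\[
u(x_m+v)=u(x_m)e^{is_1^+v},\qquad u(x'+v')=u(x')e^{is_1^-v'}.
\]
The formulas for $u$ on $A_1$ and on $A_j$ give
\[
u(x_m)u(x')=u(x_l)^2,\qquad u(x_m+v)u(x'+v')=u(x_l+v_{l,j})^2 .
\]
Therefore $e^{i(s_1^+v+s_1^-v')}=\big(u(x_l+v_{l,j})/u(x_l)\big)^2$. Letting $l\to\infty$ and using uniform continuity, we get $e^{i(s_1^+-s_1^-)v}=1$. This is false when $m$ is large, because $v$ is then small and non-zero. The claim follows.

If there is at least one progression, the derivative of the phase of $u$ therefore agrees outside a compact set with a periodic step function $\sigma$. If there is none, put $\sigma=0$. The function $u_1(x)=\exp(i\int_0^x\sigma)$ is a character times a periodic polygonal function, so $u\overline{u_1}=\widehat\nu$ for some measure $\nu$. Moreover $\widehat\nu(x)=c_\pm e^{ia_\pm x}$ when $\pm x$ is large, with $|c_\pm|=1$. The means of $\widehat\nu(x)e^{-ia_+x}$ over the two half-lines both equal $\nu(\{a_+\})$. So $a_-=a_+$ and $c_-=c_+$, and $u=c_+e^{ia_+x}u_1$ outside a compact set.
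\end{proof}

\section{Connected groups}

The main step is to show that the hypersurfaces along which the phase bends cannot cross.

\begin{prop}\label{simply}
Let $H$ be a simply connected Lie group, and let $u\in B(H)$ be unimodular with $\Lambda(u)<\infty$. Then $u=\chi\cdot(w\circ\theta)$ for some character $\chi$, some continuous homomorphism $\theta:H\to\R$, and some continuous function $w:\R\to\T$.
\end{prop}

\begin{proof}
Write $u=e^{i\phi}$, with $\phi$ continuous.

\emph{Reduction to a vector group.} Let $X_1,\dots,X_m$ be a basis of the Lie algebra $\mathfrak h$, regarded as left invariant vector fields. Apply Proposition \ref{jumps} to the subgroups $t\mapsto\exp tX_i$. We obtain a set $Z$, which is a finite union of proper closed cosets, such that outside $Z$ each $X_i\phi$ exists and takes finitely many values. The set $Z$ is closed and null.

Near a point outside $Z$, and for small $\ep>0$, we have $X_i\phi(h)=(\phi(h\exp\ep X_i)-\phi(h))/\ep$. So $X_i\phi$ is continuous, and hence locally constant, on $H\setminus Z$. It follows that $\phi$ is smooth there and that $Y\phi=0$ there for every $Y\in[\mathfrak h,\mathfrak h]$.

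Fix such a $Y$. By Fubini's theorem, for almost every $h$ the piecewise linear function $t\mapsto\phi(h\exp tY)$ has slope $0$ almost everywhere, and so is constant. By continuity this holds for every $h$. Thus $u$ is constant on the cosets of the commutator subgroup. That subgroup is closed and the quotient is a vector group, so we may assume that $H=\R^m$.

A proper closed subgroup of $\R^m$ is annihilated by a non-trivial character. So the argument just given shows that $\phi$ is affine on each cell of a locally finite family $\mathcal P$ of hyperplanes. Call a point of $P\in\mathcal P$ \emph{regular} if it lies on no other member of $\mathcal P$. Call $P$ a \emph{crease} if, at some regular point of $P$, the gradients of $\phi$ on the two sides differ. By continuity, the difference of these gradients is always normal to $P$.

\emph{The gradient on each side of a crease is the same at all its regular points.} Let $x$ be a regular point of $P$ at which the two gradients differ, and let $\gamma$ be a one-parameter subgroup transverse to $P$. Then $(x,u(x))\in E:=E_\gamma(s,s')$ for some $s\ne s'$. Let $x'$ be another regular point of $P$, put $x_t=x+t(x'-x)$, and let $a$ be the derivative of $\phi(x_t)$ at $t=0$. By Proposition \ref{jumps}, the function
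\[
f(t)=\one_E\big(x_t,\,u(x)e^{iat}\big)
\]
belongs to $B(\R_d)$. It equals $1$ near $t=0$.

The point $x_t$ is regular for all but finitely many $t$ in $[0,1]$. Between consecutive exceptional values, $D^\pm_\gamma u(x_t)$ are constant and $\phi(x_t)$ is affine in $t$. Suppose that $f=1$ on the interval ending at an exceptional value $t_0$. Then $u(x_{t_0})=u(x)e^{iat_0}$, so $f$ is constant immediately to the right of $t_0$. By Lemma \ref{nojump} this constant is $1$, and then $f=1$ up to the next exceptional value. By induction, $f(t)=1$ for all non-exceptional $t$ in $[0,1]$.

Thus the transverse slopes at $x'$ are again $s$ and $s'$, and $\phi(x')=\phi(x)+a$. As $x'$ was arbitrary, the second fact shows that $\phi$ is affine on $P$. Together, the two facts prove the assertion.

\emph{All creases are parallel.} Suppose that two distinct creases $P$ and $Q$ meet. Choose $x_0\in P\cap Q$ such that every member of $\mathcal P$ through $x_0$ contains $P\cap Q$. The $r\ge2$ creases through $x_0$ cut a neighbourhood of $x_0$ into $2r$ sectors, and $\phi$ is affine on each sector. Let $\xi_j$ $(j\in\Z/2r\Z)$ be the gradients in cyclic order, and let $P_j$ be the crease separating sectors $j$ and $j+1$.

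Sectors $j+1$ and $j+r$ adjoin $P_j$ on the same side, so $\xi_{j+r}=\xi_{j+1}$. Likewise $\xi_{j+r+1}=\xi_j$. These relations hold for all $j$, so $\xi_{j+2}=\xi_j$. Then $\xi_2-\xi_1=\xi_2-\xi_3$ is a non-zero vector normal to both $P_1$ and $P_2$, which is absurd.

So the creases are level sets of one linear functional $\theta$, and the gradients of $\phi$ on any two cells differ by a multiple of $\theta$. Hence $\phi$ is the sum of a linear function and a continuous function of $\theta$.
\end{proof}

\begin{thm}\label{main}
Let $H$ be a connected locally compact group, and let $u\in B(H)$ be unimodular.
\begin{itemize}
\item[1.] The following statements are equivalent:
\begin{itemize}
\item[(a)] $\Lambda(u)<10^{-7}$;
\item[(b)] $\|u^n\|=o(\log n)$;
\item[(c)] $u$ is affine.
\end{itemize}
\item[2.] The following statements are equivalent:
\begin{itemize}
\item[(a)] $\Lambda(u)<\infty$;
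\item[(b)] $\|u^n\|=O(\log n)$;
\item[(c)] $u=\chi\cdot(w\circ\theta)$, where $\chi$ is a character of $H$, and either
\begin{itemize}
\item[(i)] $\theta$ is a character of $H$ and $w$ is polygonal on $\T$, or
\item[(ii)] $\theta:H\to\R$ is a continuous homomorphism and $w$ is polygonal and periodic at infinity.
\end{itemize}
\end{itemize}
\end{itemize}
\end{thm}

\begin{proof}
In both parts (c) implies (b), by Lemma \ref{upper} in part 2, and (b) implies (a). It remains to show that if $\Lambda(u)<\infty$ and $u$ is not affine, then $\Lambda(u)\ge10^{-7}$ and 2(c) holds.

Take $L_j$ and $\iota_j$ from Lemma \ref{lie}, and let $D=\bigcup_j\iota_j(L_j)$, a dense subgroup of $H$. By Proposition \ref{simply},
\[
u\circ\iota_j=\chi_j\cdot(w_j\circ\theta_j)
\]
for each $j$. Since $D$ is dense, some $u\circ\iota_{j_0}$ is not affine. Then $\theta_{j_0}\ne0$ and $w_{j_0}$ is not affine. Choose a one-parameter subgroup of $L_{j_0}$ on which $\theta_{j_0}$ is non-zero. Let $\gamma$ be its image in $H$, and let $\gamma_j$ be its image in $L_j$ for $j\ge j_0$. The function $u\circ\gamma$ is not affine, so Theorem \ref{kahane} gives $\Lambda(u)\ge10^{-7}$.

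By Theorem \ref{line}, $u(\gamma(t))=e^{iat}w(t)$, where $w$ is polygonal and periodic at infinity. Let $\Pi$ be the group of all $p\in\R$ for which $w(\cdot+p)/w$ is constant. It preserves the non-empty discrete set $Z(w)$, so it is trivial or infinite cyclic. In the second case we adjust $a$ so that $w$ is $\Pi$-periodic. The map $(c,t)\mapsto c\,w(\cdot+t)$ is then injective on $\T\times\R/\Pi$, and it is continuous for the uniform norm. We claim that
\begin{equation}\label{embed}
\|c\,w(\cdot+t)-w\|_\infty\to0\quad\text{implies}\quad(c,t)\to(1,0)\ \text{ in }\ \T\times\R/\Pi .
\end{equation}
If $\Pi\ne\{0\}$, this follows from compactness. If $\Pi=\{0\}$, then $w=w_0+f$, where $w_0$ is periodic and $f\ne0$ has compact support. The uniform norm of the periodic part $c\,w_0(\cdot+t)-w_0$ is at most that of $c\,w(\cdot+t)-w$. So the latter norm is at least $\frac12\|f\|_\infty$ when $|t|$ is large. Thus $t$ stays bounded, and compactness applies again.

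Let $j\ge j_0$. Since $u\circ\gamma$ is not affine, $\theta_j\circ\gamma_j\ne0$. We rescale $\theta_j$ so that $\theta_j(\gamma_j(t))=t$, and move a character from $w_j$ to $\chi_j$ so that $\chi_j(\gamma_j(t))=e^{iat}$. Then $w_j=w$, and for $h=\iota_j(l)$ we have
\[
u(h\gamma(t))=e^{iat}\,\chi_j(l)\,w(\theta_j(l)+t)\qquad(t\in\R).
\]
By injectivity, the pair $(\chi_j(l),\theta_j(l)+\Pi)$ depends only on $h$. It therefore defines a homomorphism $(\chi,\theta):D\to\T\times\R/\Pi$. Moreover,
\[
\|\chi(h)\,w(\cdot+\theta(h))-w\|_\infty=\sup_t|u(h\gamma(t))-u(\gamma(t))|,
\]
and this tends to $0$ as $h\to e$, by the uniform continuity of $u$. By (\ref{embed}), $(\chi,\theta)$ is continuous, so it extends continuously to $H$. The identity $u=\chi\cdot(w\circ\theta)$ holds on $D$, and hence on $H$. We are in case (i) if $\Pi\ne\{0\}$, and in case (ii) otherwise.
\end{proof}

\begin{cor}\label{spine}
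Let $H$ be connected, and let $u\in B(H)$ be unimodular with $\Lambda(u)<\infty$. Then $u\in A^*(H)$. More precisely, $u\in A^*_{\mathcal D}(H)$ for $\mathcal D=\{\tau_{ap},\ \tau_{ap}\vee\tau\}$, where $\tau$ is induced by a continuous homomorphism of $H$ into $\R$.
\end{cor}

\begin{proof}
In case (i) of Theorem \ref{main}, $u$ is the composition of an element of $A(\T^2)$ with the homomorphism $(\chi,\theta)$, so $u\in A_{\tau_{ap}}(H)$. In case (ii) we may assume that $\theta$ is onto, and we let $\tau$ be the topology it induces. By Lemma \ref{upper}, $w=w_0+f$ with $w_0$ periodic and $f\in A(\R)$. Then $\chi\cdot(w_0\circ\theta)\in A_{\tau_{ap}}(H)$ and $\chi\cdot(f\circ\theta)\in A_{\tau_{ap}}(H)A_\tau(H)\subseteq A_{\tau_{ap}\vee\tau}(H)$.
\end{proof}

\section{Homomorphisms of Beurling algebras}

Let $G$ be a compact abelian group, and let $\omega:\widehat G\to[1,\infty)$ be submultiplicative. The Beurling algebra $A_\omega(G)$ consists of the functions $f$ in $A(G)$ with $\sum_\kappa|\widehat f(\kappa)|\omega(\kappa)<\infty$. The weight measures how far we have relaxed the uniform bound in the homomorphism problem.

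\begin{thm}\label{hom}
Let $H$ be a connected locally compact group, and let $\Phi:A_\omega(G)\to B(H)$ be a non-zero homomorphism.
\begin{itemize}
\item[1.] Suppose that $\omega(\kappa^n)=o(\log n)$ for each $\kappa\in\widehat G$. Then $\Phi f=f\circ\alpha$, where $\alpha:H\to G$ is a translate of a continuous homomorphism. In particular, $\Phi$ extends to a completely contractive homomorphism of $A(G)$.
\item[2.] Suppose that $\omega(\kappa^n)=O(\log n)$ for each $\kappa\in\widehat G$. Then the range of $\Phi$ lies in the spine $A^*(H)$.
\item[3.] If $G=\T$ and $\omega(n)=\log(e+|n|)$, the non-zero homomorphisms are exactly the maps $f\mapsto f\circ u$, with $u$ as in Theorem \ref{main}.2(c).
\end{itemize}
\end{thm}

\begin{proof}
Since $B(H)$ is semisimple, $\Phi$ is bounded. Since $H$ is connected, $\Phi1=1$. Put $u_\kappa=\Phi\kappa$, so that $\|u_\kappa^n\|\le\|\Phi\|\omega(\kappa^n)$ for all $n\in\Z$. In each of the three cases this forces $|u_\kappa|=1$. By Pontryagin duality there is a continuous map $\alpha:H\to G$ with $u_\kappa=\kappa\circ\alpha$ for all $\kappa$, and then $\Phi f=f\circ\alpha$.

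In part 1, every $\kappa\circ\alpha$ is affine by Theorem \ref{main}.1, so $\alpha$ is a translate of a homomorphism. Such maps induce complete contractions \cite{Il-Sp}. Part 2 follows from Corollary \ref{spine}, because the characters span a dense subspace of $A_\omega(G)$. Part 3 is a restatement of Theorem \ref{main}.2.
\end{proof}

Part 3 shows that the hypothesis of part 1 cannot be weakened to $O(\log n)$. The description in part 3 also fails for every weight that grows faster than $\log n$. This follows from Lebedev's examples \cite{Leb10}, and we include a simpler one.

\begin{ex}
Suppose that $\omega(n)/\log n\to\infty$. Let $T_k$ be tent functions of height one, supported on disjoint subintervals of $[0,1]$. The norm of $e^{i\lambda T_k}-1$ in $A(\R)$ does not depend on $k$, and it is at most $C\log(1+\lambda)$ for $\lambda>0$. For $\lambda\le1$ this follows from the power series, and for $\lambda\ge1$ from the proof of Lemma \ref{upper}. Let $u=\exp(i\sum_k\ep_kT_k)$, extended $2\pi$-periodically, where $0<\ep_{k+1}\le\ep_k/2\le1/2$. Then $u^n-1=\sum_k(e^{in\ep_kT_k}-1)$ on a period, so
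\[
\|u^n\|_{A(\T)}\le C\big(1+\#\{k:\ep_k\ge1/n\}\big)\log(1+n).
\]
This is $O(\omega(n))$ if the $\ep_k$ decrease fast enough. But $u$ has infinitely many break points.
\end{ex}

\begin{ex}
There is no threshold without connectedness. Let $H=\{\pm1\}^\N$, and let $C_k$ be the open coset consisting of the points whose first negative coordinate is the $k$th. For $u=\exp(i\sum_k\ep_k\one_{C_k})$ we have $\|u^n\|\le1+\sum_k\min(2,n\ep_k)$. This bound grows as slowly as we please if the positive numbers $\ep_k$ decrease fast enough. Yet $u$ takes infinitely many values, so it is not piecewise affine on $H$.
\end{ex}

\begin{remark}
Our lower bounds concern the means of the norms $\|u^n\|$. We do not know whether $\liminf_n\|u^n\|/\log n>0$ for every non-affine $u$. Also, $H$ may be any connected group in Theorem \ref{hom}, but $G$ is abelian. We have not treated weighted Fourier algebras of non-abelian groups $G$.
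\end{remark}

\end{document}
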